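\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\sD}{\mathsf D}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Blow-up for the semi-geostrophic system]{Finite time blow-up for the 3-D periodic semi-geostrophic system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that classical solutions of the unforced 3-D semi-geostrophic system with periodic boundary conditions can blow up in finite time. The initial density in dual variables is continuous, smooth outside one point, and arbitrarily close to $1$ in the critical Besov space $B^0_{\infty,1}$. All data close to $1$ in this space have unique classical solutions for a long time, and the 2-D Euler equation is globally well posed in it. The singularity is produced by an infinite sequence of shear flows, each of which builds a much faster one out of small oscillations.
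\end{abstract}

\section{Introduction}

The semi-geostrophic system (SG) describes slow, rotation dominated motions of the atmosphere and the ocean, and it is the standard model for the formation of fronts \cite{HB}. For constant Coriolis parameter, under the convexity condition of Cullen and Purser \cite{CP}, it can be written in dual variables as a transport equation coupled to the Monge-Amp\`ere equation. This is a fully nonlinear analogue of the vorticity form of the 2-D Euler equation. Global weak solutions were obtained by Benamou and Brenier \cite{BB}, and in physical space by Cullen and Feldman \cite{CF} and by Ambrosio, Colombo, De Philippis and Figalli \cite{ACDF}.

Classical solutions are known to exist only for a limited time. Loeper \cite{Lo} constructed them on the torus for Dini continuous densities. Cheng, Cullen and Feldman \cite{CCF} treated variable Coriolis parameter, Silini \cite{Si} treated curved domains, and Armegioiu \cite{Ar} extended the lifespan of small 2-D solutions. The basic question left by these works is whether periodic classical solutions persist. The proof for the Euler equation fails because the Hessian of a solution of the Monge-Amp\`ere equation can grow like a power of the H\"older norm of the density, rather than like its logarithm \cite{Wa,FJM}. The examples showing this are static, and the flow need not produce them. Indeed, Mooney and Sen \cite{MS} recently proved that 2-D rotating waves with density between positive constants always have bounded Hessian.

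In this paper we show that in three dimensions classical solutions do not always persist. There is no boundary and no force, and the density stays continuous and close to $1$. We work in $B^0_{\infty,1}$, the critical space in which Vishik \cite{Vi} proved global well-posedness of the 2-D Euler equation. It consists of continuous functions and contains the Dini continuous ones. Our construction gives no modulus of continuity, so it does not decide the question for Dini, H\"older or smooth densities. It also does not apply in two dimensions.

Several ideas come from other works. Building a singularity from layers, each amplified by the preceding one, is the method of C\'ordoba and Mart\'inez-Zoroa; see \cite{CFM}, and \cite{ABC} for the 3-D Euler equation. Inflation of a critical norm by a large Lagrangian deformation is due to Bourgain and Li \cite{BL}. We use short waves along a trajectory as in \cite{LH}, and high order approximate solutions as in \cite{Gr}. The pattern in Section \ref{sec-MA} is a variant of Wang's example \cite{Wa}, and we study it by the partial Legendre transform, as in \cite{DS,MS}.

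\section{Formulation of the problem and main results}

We consider SG with unit Coriolis parameter on $\bT^3=\bR^3/\bZ^3$:
\[
(\partial_t+\mathbf u\cdot\nabla)\nabla P=J(\nabla P-x),\qquad \nabla\cdot\mathbf u=0,\qquad J\xi=(-\xi_2,\xi_1,0).
\]
Here $P$ is convex and $P-|x|^2/2$ is periodic. In terms of the Legendre transform $\varphi=P^*$ the system reads
\begin{equation}\label{SG}
\partial_t\rho+\dv(\rho U)=0,\qquad U=J(y-\nabla\varphi),\qquad \det D^2\varphi=\rho,
\end{equation}
where $\varphi$ is convex, $\varphi-|y|^2/2$ is periodic with mean zero, and $\int_{\bT^3}\rho=1$. Note that $\dv U=0$. A \emph{weak solution} is a bounded, weakly continuous $\rho\ge0$ which satisfies \eqref{SG} in distributions, $\nabla\varphi$ being the optimal map from $\rho$ to Lebesgue measure. It is \emph{classical} on a time interval if $\rho>0$ and $\varphi$ is continuous in time with values in $C^2$. Then $P$ is $C^2$ and uniformly convex, and $\rho$ is transported by a $C^1$ flow.

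We write $B=B^0_{\infty,1}(\bT^3)$. Its norm is $\|f\|_B=\sum_{j\ge-1}\|\Delta_jf\|_\infty$, where $\Delta_j$ are the Littlewood-Paley projections. The main result is the following.

\begin{thm}\label{main}
There is a constant $C$ with the following property. For every small $\eps>0$ there exist a density $\rho_0$, smooth outside one point and satisfying $\|\rho_0-1\|_B\le\eps$, and a time $T\le C\eps^{-41}$, such that \eqref{SG} has a classical solution on $[0,T)$ with initial density $\rho_0$ and
\begin{equation}\label{blow}
\int_0^T\|D^2\varphi(t)\|_\infty\,dt=\infty .
\end{equation}
The density extends continuously to $[0,T]\times\bT^3$.
\end{thm}

Since $\det D^2\varphi$ is bounded, \eqref{blow} implies that $D^2P$ is also unbounded as $t\to T$. Thus the gradient of the geostrophic wind or of the temperature blows up. The next theorem shows that this is not caused by a failure of local solvability in $B$.

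\begin{thm}\label{local}
There is $c>0$ such that, if $\|\rho_0-1\|_B\le\eps\le c$, then \eqref{SG} has a classical solution on $[0,c\,\eps^{-1}\log(1/\eps)]$. Any classical solution coincides, on its interval of existence, with every weak solution having the same initial density.
\end{thm}

Vishik's argument combines a transport estimate in $B$ with a linear bound of the velocity gradient by the $B$ norm. For \eqref{SG} the second bound holds while $\|\rho-1\|_B$ is small, but then fails badly. A pattern of amplitude $1/n$, repeated on $n^3$ nested scales, can multiply the Hessian by about $e^{n^2}$. We make the flow create such patterns, as follows.

Suppose that the linearized flow along some trajectory is a shear for a long time. A family of weak plane waves turns the shear into a flow which stretches exponentially. This flow converts an oscillation that is small in $B$ into a nested pattern. The pattern is almost invariant in one horizontal direction, so it hardly moves. At its center the linearized flow is again a shear, much faster than the first, and the procedure can be repeated. The third dimension is essential: the rate of the shear is measured by the horizontal minor of $D^2\varphi$, which in two dimensions would be $\rho$ itself.

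In Section \ref{sec-ins} we insert a small scale oscillation into a smooth solution, and reduce its evolution to a cell problem in one or two variables. In Section \ref{sec-MA} we estimate the Monge-Amp\`ere equation on the cell and construct the pattern. In Section \ref{sec-cell} we solve the cell problem which creates the pattern. Section \ref{sec-it} contains the iteration step, and in Section \ref{sec-lim} we pass to the limit. Theorem \ref{local} is proved in Section \ref{sec-uniq}, which is independent of the others.

\section{Insertion of oscillations}\label{sec-ins}

Smooth positive data give a smooth solution of \eqref{SG}, which can be continued as long as $D^2\varphi$ is bounded. This follows from \cite{Lo} and Schauder estimates. We also use that, for $\rho$ between positive constants,
\begin{equation}\label{poly}
\|D^2\varphi\|_{C^{k,\alpha}}\le C_k(1+\|\rho\|_{C^{k,\alpha}})^{C_k}.
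\end{equation}
The case $k=0$ is the result of \cite{FJM}, and the others follow by Schauder estimates and scaling. For the remaining standard facts on the Monge-Amp\`ere equation we refer to \cite{Fi}.

Let $\varphi$ be a smooth solution on $[0,t_*]$, and let $Y_t$ be the flow of $U$. We call $A(t)=D^2\varphi(t,Y_t(a_0))$ the \emph{Hessian path} at $a_0$. Given any path $A(t)$ of positive symmetric matrices, a \emph{wave vector} is a solution of
\begin{equation}\label{wave}
\dot\xi=(I-A)J\xi .
\end{equation}
For a Hessian path this is the equation for the gradient of a transported function. Put
\[
[\xi,\eta]=\xi\cdot J\eta,\qquad \langle\xi,\eta\rangle_t=\xi\cdot A(t)^{-1}\eta,\qquad |\xi|_t^2=\langle\xi,\xi\rangle_t,\qquad \xi_h=(\xi_1,\xi_2).
\]
The bracket of two wave vectors is constant in time. The constant vector $e_3$ is a wave vector, and $[e_3,\cdot\,]=0$.

Let $d\in\{1,2\}$, and let $\eta^1,\dots,\eta^d$ be independent wave vectors. Set $G_{il}(t)=\langle\eta^i,\eta^l\rangle_t$, and $w=[\eta^1,\eta^2]$ if $d=2$. The \emph{cell problem} for functions $\varrho,\phi$ of $(t,\theta)$, $\theta\in(\bR/2\pi\bZ)^d$, is
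\begin{equation}\label{cell}
\partial_t\varrho+w\nabla^\perp\phi\cdot\nabla\varrho=0,\qquad \det(I+GD^2\phi)=\varrho,\qquad G^{-1}+D^2\phi>0 .
\end{equation}
Here $\phi$ has mean zero and $\nabla^\perp=(-\partial_2,\partial_1)$. For $d=1$ the transport term is absent. For $d=2$ this is a 2-D system of the type \eqref{SG} and has the same local theory: smooth solutions persist while $\varrho$ is bounded in $C^1$, and depend smoothly on the data and on $G$.

For a smooth $r(\theta)$ with mean zero, let $\|r\|_*$ be the infimum of
\[
\|r_0\|_\infty+\sum_p|\widehat{(r-r_0)}(p)|
\]
over the trigonometric polynomials $r_0$ for which the numbers $|\sum_ip_i\eta^i(0)|$, with $p$ a frequency of $r_0$, all lie in one interval $[R,2R]$, $R>0$.

\begin{prop}\label{insert}
Let $\varphi$, $A$, $\eta^i$ be as above, with $\rho\le3$, and let $|r|\le1/2$. Suppose that for every $\chi\in[0,1]$ the problem \eqref{cell} with initial value $1+\chi r$ has a smooth solution $\phi^\chi$ on $[0,t_*]$. Let $\theta(t)$ be a trajectory of $w\nabla^\perp\phi^1$ (a constant if $d=1$). Then for every $\delta>0$ there are a smooth solution $\varphi'$ on $[0,t_*]$ and a point $a_0'\in B_\delta(a_0)$ such that:

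{\rm(a)} $\rho'(0)=\rho(0)$ outside $B_\delta(a_0)$, and $\|\rho'(0)-\rho(0)\|_B\le C\|r\|_*+\delta$ with $C$ absolute;

{\rm(b)} the Hessian path of $\varphi'$ at $a_0'$ is within $\delta$, in $C^2([0,t_*])$, of
\[
A(t)+\sum_{i,l}\partial_{il}\phi^1(t,\theta(t))\,\eta^i\otimes\eta^l;
\]

{\rm(c)} at each time, $\|\rho'-\rho\|_\infty\le3\|r\|_\infty+\delta$ and
\[
\|D^2\varphi'-D^2\varphi\|_\infty\le\sup_{\chi,\theta}\Big|\sum_{i,l}\partial_{il}\phi^\chi\,\eta^i\otimes\eta^l\Big|+\delta .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the leading term.} The gradients of $\Theta_i(t,y)=\eta^i(0)\cdot(Y_t^{-1}(y)-a_0)$ are wave vectors along the trajectories starting near $a_0$. Take a cutoff $\chi(a)$ equal to $1$ near $a_0$. If its support is small enough, then along each trajectory $Y_t(a)$ the cell problem with data $1+\chi(a)r$ has a smooth solution, as close as we wish to $\phi^{\chi(a)}$. Denote it by $\phi(t,y,\theta)$, $y=Y_t(a)$, and extend it by zero.

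For a large parameter $N$ we use finite sums of powers of $N$ with coefficients smooth in $(t,y,\theta)$. They are evaluated at $\theta=N\Theta(t,y)$ and differentiated by the chain rule. The symbol $O(N^{-l})$ refers to the powers which occur. Let $\langle f\rangle$ be the average in $\theta$. The average of a derivative is the derivative of the average. Define
\[
\E(\psi)=\partial_t\det D^2\psi+\dv\big(\det D^2\psi\;J(y-\nabla\psi)\big).
\]
Put $\psi=\varphi+N^{-2}\phi$. Then $\det D^2\psi=\rho\varrho+O(N^{-1})$. Since $\rho$ and $\Theta$ are transported by $U$, equation \eqref{cell} gives $\E(\psi)=O(N^{-1})$.

The cofactor matrix $C^{ab}$ of $D^2\psi$ is divergence free. Hence the variations of $\det D^2\psi$ and of $\partial_k\psi\det D^2\psi$ in a direction $f$ are
\[
\partial_{ab}(C^{ab}f)\qquad\text{and}\qquad \partial_{ab}(\partial_k\psi\,C^{ab}f)-\partial_k(f\det D^2\psi).
\]
It follows that adding $N^{-l-2}f(t,y,\theta)$, $l\ge0$, to $\psi$ changes $\langle\E\rangle$ only by $O(N^{-l-2})$. In particular, the following holds with $l=1$:
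\begin{equation}\label{order}
\E(\psi)=O(N^{-l}),\qquad \langle\E(\psi)\rangle=O(N^{-l-1}).
\end{equation}

\emph{Step 2: correctors.} Assume \eqref{order}. First add $N^{-l-1}f(t,y)$ to $\psi$. This changes $\E$ by $O(N^{-l})$. The minors of $D^2\psi$ are divergences, so their averages equal the minors of $D^2\varphi$ up to $O(N^{-1})$. Thus $\langle\E\rangle$ changes by $N^{-l-1}\E'(\varphi)f+O(N^{-l-2})$. The equation $\E'(\varphi)f=g$ is a linear transport equation for $\cof D^2\varphi:D^2f$, with a nonlocal term of lower order. It has a smooth solution with $f(0)=0$ whenever $g$ has integral zero. Since $\langle\E\rangle$ has integral zero, we can achieve $\langle\E\rangle=O(N^{-l-2})$.

Now the coefficient of $N^{-l}$ in $\E$ has average zero in $\theta$, and so it vanishes outside $Y_t(\operatorname{supp}\chi)$. Adding $N^{-l-2}f(t,y,\theta)$ changes this coefficient by $\rho$ times the linearized cell operator applied to $f$. We remove it by solving the linearized cell problem along each trajectory, with $f(0)=0$. By Step 1, \eqref{order} now holds with $l+1$. We continue up to a large order $l$, to be fixed below.

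\emph{Step 3: the exact solution.} Let $\varphi'$ be the solution with initial density $\det D^2\psi(0)$. Constants may now depend on everything except $N$, but the exponents $C_k$ will not depend on $l$. We have $C^{-1}I\le D^2\psi\le CI$. Also $\E(\psi)=-\dv(v\det D^2\psi)$ with $v$ smooth and $|v|\le CN^{-l}$. Lemma \ref{stab} gives
\[
\|\nabla\varphi'-\nabla\psi\|_{L^2}\le CN^{-l}.
\]
As long as $\|D^2\varphi'-D^2\psi\|_\infty\le1$, the velocity is Lipschitz uniformly in $N$, and so $|\nabla\rho'|\le CN$. Using \eqref{poly} and the transport equation alternately, we bound the derivatives of $\varphi'$ of order $k$, in space and time, by $CN^{C_k}$. The same bounds hold for $\psi$. If $l$ is large, interpolation shows that the derivatives of $\nabla\varphi'-\nabla\psi$ up to order $6$ are bounded by $CN^{-10}$. Hence, for large $N$, the solution exists on $[0,t_*]$ and satisfies this bound.

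\emph{Step 4: conclusions.} Property (c) is now clear. Choose $a_0'=a_0+O(N^{-1})$ with $N\Theta(0,a_0')=\theta(0)$. Along its trajectory, the quantities $a=Y_t^{-1}(y)$ and $\theta=N\Theta$ solve $\dot a=O(N^{-1})$ and $\dot\theta=w\nabla^\perp\phi+O(N^{-1})$. The errors remain $O(N^{-1})$ after differentiation in time. This gives (b).

For (a), the difference $\rho'(0)-\rho(0)$ is supported in $\operatorname{supp}\chi$. It equals $u\,r(N\Theta)$, with $u=\chi\rho(0)$, up to an error which is $O(N^{-1/2})$ in $C^{1/2}\subset B$. Let $r_0$ be as in the definition of $\|r\|_*$. Up to an error tending to zero, $u\,r_0(N\Theta)$ has its spectrum in a bounded number of dyadic shells. So its $B$ norm is at most $C\|r_0\|_\infty+o(1)$. The same applies to each Fourier mode of $r-r_0$. The tail of the Fourier series is negligible uniformly in $N$, because $\|ue^{i\xi\cdot y}\|_B$ is bounded independently of $\xi$.
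\end{proof}

\begin{rem}\label{plane}
Take $d=1$, $r=\mu\cos\theta$ and $\theta(t)=0$. The cell problem is explicit, and the new path is
\begin{equation}\label{pw}
A+\mu\,\eta\otimes\eta/|\eta|_t^2 .
\end{equation}
We call this operation adding a \emph{plane wave} of amplitude $\mu$. It changes $\rho(0)$ in $B$ by at most $C|\mu|+\delta$, and $D^2\varphi$ by at most $|\mu||A|+\delta$.

The wave vectors and the solutions of \eqref{cell} depend continuously on the path $A$. So in a finite sequence of insertions the numbers $\delta$ can be chosen, last to first, to make the total error as small as we wish. We shall therefore compute as if (b) were exact.
\end{rem}

\section{Estimates for the Monge-Amp\`ere equation on the cell}\label{sec-MA}

In Sections \ref{sec-MA}--\ref{sec-lim}, $C$ and $c$ are absolute positive constants, and $n$ is a sufficiently large integer. In this section $d=2$ and time is fixed. For a solution of $\det(I+GD^2\phi)=\varrho$ we put
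\[
\M=I+G^{1/2}D^2\phi\,G^{1/2}.
\]
The matrix $G$ will be extremely anisotropic, so we need bounds which do not depend on it.

\begin{lem}\label{unif}
Let $\varrho$ be smooth, $1/2\le\varrho\le2$, and $L=2+\|\varrho\|_{H^{10}}$. Then $\|\M\|_{H^{10}}\le L^C$ for every $G>0$.
\end{lem}

\begin{proof}
Write $\theta=Sz$, where $SS^T$ is a multiple of $G$ and $|Se_1|=1$ is the least singular value of $S$. We obtain a convex $\psi(z)$ with $\det D^2\psi=\varrho$, whose Hessian is $\M$ up to a fixed rotation. The function $\psi-|z|^2/2$ is periodic for a lattice with generators of length at most $2\pi$. Hence $|\nabla\psi-z|\le C$. By Caffarelli's theorem, $\nabla\psi$ is H\"older continuous on unit balls, with absolute constants. Moreover $|\partial_{z_1}\varrho|\le CL$.

Use $p=\psi_1$ and $z_2$ as coordinates, and write $z_1=x(p,z_2)$. Then
\[
x_p=1/\psi_{11},\qquad x_2=-\psi_{12}/\psi_{11},\qquad \partial_p(\varrho x_p)+x_{22}=0 .
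\]
Since $x-p$ is bounded, $x$ is H\"older continuous by De Giorgi's theorem. So $\varrho$ is $C^\alpha$ in $p$, with constant $CL$, uniformly in $z_2$.

We use the following theorem of Dong \cite{Do}. Suppose $\dv(a\nabla x)=0$, where $a$ is uniformly elliptic, $C^\alpha$ in the first variable and measurable in the second. Then $\partial_1x$ and $a^{2j}\partial_jx$ satisfy interior $C^\alpha$ estimates. Applied on balls of radius $L^{-C}$, this bounds $x_p$ and $x_2$ in $C^\alpha$ by $L^C$.

The positive function $v=x_p$ solves $\partial_p(\varrho v_p+\beta v)+v_{22}=0$, where $\beta=x_p\,\partial_{z_1}\varrho$ is bounded by $L^C$. So it satisfies Harnack's inequality on balls of radius $r=L^{-C}$. The H\"older continuity of $\psi_1$ gives $x(p+r,z_2)-x(p,z_2)\ge cr^C$. Hence $v\ge L^{-C}$. Thus $\psi_{11}$, $1/\psi_{11}$ and $\psi_{12}$ have H\"older norms at most $L^C$ in $z$, and also in $\theta$, because $|S^{-1}|=1$. Since $\psi_{22}=(\varrho+\psi_{12}^2)/\psi_{11}$, we get $\|\M\|_{C^\alpha}\le L^C$ for some absolute $\alpha>0$.

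Let $\mathcal N=G^{1/2}D^2f\,G^{1/2}$ with $f$ periodic. Then $\int\det\mathcal N=0$, and
\[
\det\M\;\operatorname{tr}\big((\M^{-1}\mathcal N)^2\big)=(\cof\M:\mathcal N)^2/\det\M-2\det\mathcal N .
\]
Therefore
\begin{equation}\label{cordes}
\|\mathcal N\|_2\le L^C\|\cof\M:\mathcal N\|_2 .
\end{equation}
Differentiating $\det\M=\varrho$ and applying \eqref{cordes}, we get for $1\le k\le10$
\[
\|D^k\M\|_2\le L^C\Big(1+\sum_{0<l<k}\big\||D^l\M|\,|D^{k-l}\M|\big\|_2\Big).
\]
Split $\M$ into its mollification at scale $\delta$ and a remainder of size $L^C\delta^\alpha$. By the Gagliardo-Nirenberg inequality the sum is at most $L^C(\delta^\alpha\|\M\|_{H^k}+\delta^{-k}\|\M\|_{H^{k-1}})$. Take $\delta$ to be a large negative power of $L$, and use induction on $k$.
\end{proof}

\begin{lem}\label{lam}
Let $Q=z_1^2/2+f(z_2)$, where $R=f''$ is measurable and $1/2\le R\le2$. Let $\psi$ be convex and continuous on $\overline{B_1}$, with
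\[
|\psi-Q|\le\eps,\qquad \|\det D^2\psi-R\|_{L^1}\le\delta,\qquad \eps+\sqrt\delta\le c .
\]
Then $|\psi-Q-\ell|\le C(\eps|z|^2+\sqrt\delta)$ in $B_{1/8}$ for some affine function $\ell$.
\end{lem}

\begin{proof}
By approximation we may take $R$ smooth. Solve $\det D^2v=R$ in $B_1$ with $v=\psi$ on $\partial B_1$. The function $v$ is smooth inside. The comparison principle and Alexandrov's estimate give $|v-\psi|\le C\sqrt\delta$. Put $\eps'=\eps+C\sqrt\delta$.

The Legendre transforms $v^*$ and $Q^*$ in the variable $z_1$ are defined on $B_{1/2}$. There $u=v^*-Q^*$ satisfies $|u|\le\eps'$ and
\[
u_{22}+R(z_2)u_{pp}=0 .
\]
All derivatives $\partial_p^ku$ solve the same equation, which has divergence form. By Caccioppoli's inequality, $\nabla\partial_p^ku$ is bounded in $L^2_{loc}$ by $C_k\eps'$. By the equation, so is $\partial_p^ku_{22}$. Hence $u_{pp}$ and $u_{p2}$ are bounded by $C\eps'$ in $B_{1/4}$. Transforming back, we get $|D^2v-D^2Q|\le C\eps'$ in $B_{1/8}$, and the lemma follows.
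\end{proof}

Now we construct the pattern. Put
\[
k=n^3,\quad \Lambda=(1+1/n)^k,\quad \sD=\diag(\Lambda^{1/2},\Lambda^{-1/2}),\quad \tau=e^{-n^6},\quad r_l=\tau^{l+1}.
\]
Thus $e^{n^2/2}\le\Lambda\le e^{n^2}$. We define two $2\pi$-periodic step functions. The function $g^\flat$ is odd, and on $[0,\pi]$ it is the indicator of
\[
\bigcup_{i=1}^k\{x:\ r_{2i}<|x-i/k|<r_0\}.
\]
For $|x|\le1$ let $h^\flat(x)=k^{-1}\#\{1\le i\le k:\ |x|<r_{2i-1}\}$. For $1<|x|\le\pi$ let $h^\flat$ be the constant which makes its mean zero. Let $g$ and $h$ be the mollifications of $g^\flat$ and $h^\flat$ at scale $\tau^{10k}$. They have mean zero, $|g|\le1$, and
\begin{equation}\label{gh}
\|g\|_{C^{20}}+\|h\|_{C^{20}}\le e^{Cn^9}.
\end{equation}

\begin{prop}\label{amp}
Suppose that $|G-I|\le\Lambda^{-1/4}$ and
\[
\big\|\varrho-1-n^{-1}\cos\theta_1\;g(\theta_2+h(\theta_1))\big\|_{C^1}\le\tau .
\]
Then $G^{-1}+D^2\phi=\sD\,(I+O(\Lambda^{-1/4}))\,\sD$ for $|\theta|\le e^{-n^{10}}$.
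\end{prop}

\begin{proof}
In $B_{r_0}$, the function $g^\flat(\theta_2+h^\flat(\theta_1))$ is the indicator of
\[
\bigcup_{i=1}^k\{|\theta_1|<r_{2i-1},\ |\theta_2|>r_{2i}\}.
\]
Define the one-dimensional profiles
\[
R_0=1,\qquad R_{2i-1}=1+n^{-1}1_{\{|\theta_1|<r_{2i-1}\}},\qquad R_{2i}=1+n^{-1}1_{\{|\theta_2|>r_{2i}\}} .
\]
For $0\le l\le2k$ and $r_l\le r\le r_{l-1}$ we have
\begin{equation}\label{near}
\|\varrho-R_l\|_{L^1(B_r)}\le Ck^2\tau r^2 .
\end{equation}
Indeed, for $l\ge1$ the step pattern differs from $R_l$ only in a rectangle with sides $2r_l$ and $2r_{l+1}$. For $l=0$ it differs from $1$ only in the strip $|\theta_1|<r_1$ and, when $r\ge1/(2k)$, in $2k$ strips of width $2r_0$. The mollification, the factor $\cos\theta_1$ and the error $\tau$ contribute at most $C\tau r^2$.

Put $M_0=G^{-1}$, $\gamma=\det M_0$ and $\psi=\frac12\theta\cdot M_0\theta+\phi$, so that $\det D^2\psi=\gamma\varrho$. For odd $l$, define $M_l$ by changing the $(1,1)$ entry of $M_{l-1}$ so that $\det M_l=(1+1/n)\gamma$. For even $l$, change the $(2,2)$ entry so that $\det M_l=\gamma$. The off-diagonal entry $m$ is never changed. So each pair of steps multiplies the $(1,1)$ entry, and divides the $(2,2)$ entry, by
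\[
1+\frac1n\,\frac{\gamma}{\gamma+m^2}.
\]
Since $|m|\le C\Lambda^{-1/4}$, we obtain $M_{2k}=\sD(I+O(\Lambda^{-1/4}))\sD$. All $M_l$ and their inverses are bounded by $C\Lambda$.

Let $Q_0=\frac12\theta\cdot M_0\theta$. For $l\ge1$ consider the strip $|\theta_1|<r_l$ if $l$ is odd, and the strip $|\theta_2|<r_l$ if $l$ is even. Let $Q_l$ be the $C^{1,1}$ function which equals $\frac12\theta\cdot M_l\theta$ in this strip and has Hessian $M_{l-1}$ outside. Then $\det D^2Q_l=\gamma R_l$, and
\begin{equation}\label{switch}
|Q_l-Q_{l-1}|\le\Lambda^C\tau\,r_{l-1}^2\quad\text{in }B_{r_{l-1}} .
\end{equation}

Let $\eps_l(r)$ be $r^{-2}$ times the distance in $L^\infty(B_r)$ from $\psi-Q_l$ to the affine functions. A linear change of variables of norm at most $\Lambda^C$ brings $Q_l$ to the form required in Lemma \ref{lam}. By that lemma and \eqref{near}, for $r_l\le r\le r_{l-1}$,
\begin{equation}\label{desc}
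\eps_l(\tau^{1/10}r)\le\Lambda^C\big(\eps_l(r)+\tau^{1/4}\big),\qquad\text{provided }\eps_l(r)\le\tau^{1/6}.
\end{equation}
To start, multiply the equation by $\phi$ and integrate over the cell:
\[
\tfrac12\int(\cof M_0+\cof D^2\psi)\nabla\phi\cdot\nabla\phi=-\gamma\int(\varrho-1)\phi .
\]
Here $\|\varrho-1\|_{L^1}\le Ck\tau$, and $|\nabla\phi|\le C$ by convexity and periodicity. Hence $\|\phi\|_\infty\le C\|\nabla\phi\|_4\le C(k\tau)^{1/4}$, and $\eps_0(1)\le\tau^{1/5}$.

Now apply \eqref{desc} ten times for each $l$, and use \eqref{switch} to pass from one $l$ to the next. The total loss is $\Lambda^{Ck}\le e^{Cn^5}$. So the proviso always holds, and $\eps_{2k}(r_{2k})\le\tau^{1/6}$.

In $B_{r_{2k}/2}$ we have $\|\varrho-1\|_{C^1}\le\tau$ and $D^2Q_{2k}=M_{2k}$. After normalizing $M_{2k}$, Caffarelli's $C^{2,\alpha}$ estimate and interpolation give $|D^2\psi-M_{2k}|\le\Lambda^C\tau^c$ in the ball of radius $\Lambda^{-C}r_{2k}$. This radius exceeds $e^{-n^{10}}$.
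\end{proof}

\section{Solving the cell problem}\label{sec-cell}

The pattern is obtained from $\cos\theta_1\,g(\theta_2)$ by a shear with profile $h$. We show that a tiny perturbation depending only on $\theta_1$ produces this shear, provided $G_{11}$ is very small for some time. Put $K=e^{n^{11}}$, and let $G^{il}$ denote the entries of $G^{-1}$.

\begin{prop}\label{write}
Let $G$ be given on $[0,t_1]$ and let $w>0$. Define
\[
W=\int_0^{t_1}\frac{dt}{G_{11}},\quad \beta(t)=\frac1W\int_0^t\frac{dt'}{G_{11}},\quad b=\frac1{wW},\quad \kappa=\sqrt{G^{22}(G^{11}+G^{22})}.
\]
Suppose that
\begin{equation}\label{frozen}
\tfrac12e^{-n^{10}}\le b\le2e^{-n^{10}},\qquad w\int_0^{t_1}\kappa\,dt\le K^{-1/3}.
\end{equation}
Let $r=n^{-1}\cos\theta_1\,g(\theta_2)-bh'(\theta_1)$ and $\chi\in[0,1]$. Then \eqref{cell} with initial value $1+\chi r$ has a smooth solution on $[0,t_1]$, and:

{\rm(i)} $\|\varrho\|_{H^{10}}$ and the Lipschitz constants of the flow and of its inverse are at most $e^{Cn^9}$;

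{\rm(ii)} $\big\|\varrho-1-\chi n^{-1}\cos\theta_1\,g(\theta_2+\chi\beta h(\theta_1))\big\|_{C^1}\le b\,e^{Cn^9}$;

{\rm(iii)} $|\M-I|\le2/n$ at every time when $\beta\le K^{-1}$ and $G_{22}\le K^{-1}G_{11}$.
\end{prop}

\begin{proof}
In this proof $L$ stands for any quantity bounded by $e^{Cn^9}$, and $\|\cdot\|$ is the $H^{10}$ norm. Put
\[
\hat\varrho(t,\theta)=\varrho(t,\theta_1,\theta_2-\chi\beta(t)h(\theta_1)),
\]
and consider the maximal interval on which $\|\hat\varrho\|\le2\|\varrho(0)\|$. There $\|\varrho\|\le L$ by \eqref{gh}, and $\|\M\|\le L$ by Lemma \ref{unif}. Hence $\|\phi_{22}\|\le LG^{22}$ and $\|\phi_{12}\|\le L\kappa$. Denote the average in $\theta_2$ by a bar. Poincar\'e's inequality in $\theta_2$ gives
\[
\|\phi_2\|\le LG^{22}\le L\kappa,\qquad \|\phi_1-\bar\phi_1\|\le L\kappa .
\]
The Monge-Amp\`ere equation is $1+G:D^2\phi+\det G\det D^2\phi=\varrho$. We average it, using $\overline{\det D^2\phi}=-\partial_1\overline{\phi_2\phi_{12}}$, and obtain
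\[
\bar\phi_1=\frac1{G_{11}}\,\partial_1^{-1}(\bar\varrho-1)+\frac1{G^{22}}\,\overline{\phi_2\phi_{12}} .
\]
Here $\partial_1^{-1}$ is the primitive with mean zero. The last term has norm at most $L\kappa$. Averaging the transport equation gives $\partial_t\bar\varrho=w\,\partial_1\overline{\phi_2\varrho}$. Since $\bar\varrho(0)=1-\chi bh'$, \eqref{frozen} implies
\[
\|\partial_1^{-1}(\bar\varrho-1)+\chi bh\|\le LK^{-1/3}.
\]
Combining these estimates, we find
\[
w\nabla^\perp\phi=-\chi\dot\beta\,(0,h(\theta_1))+v,\qquad \int\|v\|\,dt\le L(1+b^{-1})K^{-1/3}.
\]
So $\hat\varrho$ is transported by a divergence free field whose norm in $L^1_tH^{10}$ is at most $K^{-1/4}$. Consequently
\[
\|\hat\varrho\|\le\tfrac32\|\varrho(0)\|,\qquad \|\hat\varrho-\varrho(0)\|_{C^1}\le LK^{-1/4}.
\]
The maximal interval is therefore $[0,t_1]$, and (i), (ii) follow.

For (iii), let $\M^0$ be the matrix corresponding to $\phi^0=-\chi\cos\theta_1\,g(\theta_2)/(nG_{11})$. With the unit vector $e=G^{1/2}e_1/\sqrt{G_{11}}$ we have
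\[
\M^0=I+\chi n^{-1}\cos\theta_1\,g(\theta_2)\,e\otimes e+O(LK^{-1/2}),\qquad \|\M^0\|\le L .
\]
By (ii), $|\det\M-\det\M^0|\le Lb$. This difference equals $\cof\frac{\M+\M^0}2:(\M-\M^0)$. The proof of \eqref{cordes} then gives $\|\M-\M^0\|_2\le Lb$. By interpolation, $\|\M-\M^0\|_\infty\le Lb^{1/2}$, which proves (iii).
\end{proof}

\section{The iteration step}\label{sec-it}

\begin{defn}\label{shear}
A path $A$ on $[0,t_*]$ is an \emph{$n$-shear} if there are $\nu>0$, a \emph{window} $[t_0,t_*]\subset[0,t_*]$ of length $n^{40}/\nu$, and wave vectors $\zeta^1,\zeta^2$, with the following properties.

(S1) In the window, with $s=\nu(t-t_0)$, for all real $x,z$,
\[
\tfrac12|(x+sz,z)|\le|x\zeta^1+z\zeta^2|_t\le2|(x+sz,z)| .
\]

(S2) The number $\omega=[\zeta^1,\zeta^2]/\nu$ satisfies $1/n\le|\omega|\le n$.

(S3) The quantities $t_*$, $\nu$, $\|A\|_{C^2}$, $|A^{-1}|$, $|\zeta^1|$, $|\zeta^2|$ are at most $e^n$ on $[0,t_*]$.
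\end{defn}

Let $\Pi(t)$ be the span of $\zeta^1(t)$ and $\zeta^2(t)$. We write $e^{O(n)}$ for a quantity between $e^{-Cn}$ and $e^{Cn}$. By (S2) and (S3), $\nu=e^{O(n)}$, and
\begin{equation}\label{transv}
|\xi+\lambda e_3|_t=e^{O(n)}(|\xi_h|+|\lambda|)\qquad\text{for }\xi\in\Pi(t),\ \lambda\in\bR .
\end{equation}

Suppose we add plane waves whose wave vectors lie in $\Pi(t)$, with total amplitude $\sum|\mu|\le2/n$. By \eqref{wave} and \eqref{pw}, a wave vector of the new path which lies in $\Pi(t)$ at one time does so at all times. The matrix $A$ changes by a factor $1+O(1/n)$, so \eqref{transv} remains valid. The new path has $C^2$ norm at most $e^{Cn}$. To see this, differentiate \eqref{pw}, and measure matrices relative to the original $A(t)$. Each wave multiplies the norm of $\dot A$ by at most $1+C|\mu|$ and adds at most $|\mu|e^{Cn}$. Once $\dot A$ is bounded, the same holds for $\ddot A$.

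\subsection{Exponential stretching}

We look for a wave vector which is very long at time $0$, very short at a later time, and then grows again.

\begin{lem}\label{kick}
Let $A$ be an $n$-shear. Plane waves in $\Pi(t)$ of total amplitude at most $2n^{-5}$ transform $A$ into a path with the following property. There are a time $t_1\le t_*$ with $s(t_1)\ge n^{40}/4+1$, and independent wave vectors $\eta,\zeta$ in $\Pi(t)$, such that, with $W=\int_0^{t_1}|\eta|_t^{-2}dt$,
\begin{gather}
|\eta|_{t_1}=1,\qquad |\eta(0)|\ge2K,\qquad W\ge K,\label{k1}\\
\eta_h(0)\cdot\zeta_h(0)=0,\qquad |\langle\eta,\zeta\rangle_{t_1}|\le\frac{|[\eta,\zeta]|\,W}{2n}.\label{k2}
\end{gather}
\end{lem}

\begin{proof}
In the window, give $\xi=x\zeta^1+z\zeta^2$ the coordinates $(X,Z)=(x+sz,z)$. For $i=0,1,\dots,n^{40}$ in turn, add a plane wave of amplitude $\mu=n^{-46}/\omega$. Its wave vector $\xi^i$, taken for the path obtained so far, has coordinates $(0,1)$ at $s=i$. Let $\kappa_i=n^{-46}/|\xi^i|_t^2$, with the norm of that path. By \eqref{wave} and \eqref{pw}, the wave vectors of the final path in $\Pi(t)$ satisfy
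\begin{equation}\label{XZ}
\frac{dX}{ds}=c_1Z+c_3X,\qquad \frac{dZ}{ds}=c_2X-c_3Z,
\end{equation}
where
\[
c_1=1-\sum\kappa_iX_i^2,\qquad c_2=\sum\kappa_iZ_i^2,\qquad c_3=\sum\kappa_iX_iZ_i .
\]
By (S1), $|c_1-1|+c_2+|c_3|\le Cn^{-6}$. Each $\xi^i$ solves a system of the same form, so its direction turns at speed at most $2$. Hence $|Z_i|\ge\frac12|(X_i,Z_i)|$ for $|s-i|\le1/2$. It follows that $c_2\ge cn^{-46}$ in the whole window.

We draw two conclusions from \eqref{XZ}. First, $(XZ)'=c_1Z^2+c_2X^2\ge2\sqrt{c_1c_2}\,|XZ|$. So the unimodular solution matrix $E$ satisfies
\begin{equation}\label{growth}
e^{cn^{-23}|s-s'|}\le|E(s,s')|\le e^{2|s-s'|}.
\end{equation}
Second, $u=X/Z$ satisfies $u'=c_1+2c_3u-c_2u^2\ge1/2$ while $|u|\le n^{5/2}$, and once $XZ$ is positive it stays positive. So every nonzero solution satisfies
\begin{equation}\label{flat}
|Z|\le n^{-5/2}|X|
\end{equation}
outside an interval of length at most $4n^{5/2}$.

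Let $\alpha^1,\alpha^2$ be the wave vectors in $\Pi$ whose horizontal parts at time $0$ are the coordinate unit vectors. Let $\mathsf A(s)$ be the matrix of their coordinates. Then $|\det\mathsf A|=1/(\nu|\omega|)=e^{O(n)}$ and $E(s,s')=\mathsf A(s)\mathsf A(s')^{-1}$. By \eqref{growth}, $|\mathsf A(s_*)|\ge e^{cn^{17}}$ for at least one $s_*\in\{n^{40}/4,\,n^{40}/2\}$. Let $s_1$ be the first $s>s_*$ with $|E(s,s_*)|=K$. By \eqref{growth}, $1\le s_1-s_*\le Cn^{34}$. Let $t_1$ be the corresponding time, and let $\beta^1,\beta^2$ be wave vectors in $\Pi$ which are orthonormal at $t_1$.

Choose $s_0\in[s_*-17n^{5/2},s_*]$ at which all of $\alpha^1,\alpha^2,\beta^1,\beta^2$ satisfy \eqref{flat}. Let $\eta$ and $\eta'$ be the wave vectors with coordinates $(0,1)$ and $(1,0)$ at $s_0$. For a Euclidean norm on a plane with orthonormal basis $\gamma^1,\gamma^2$ we have
\[
|\xi|^2=\big([\xi,\gamma^1]^2+[\xi,\gamma^2]^2\big)/[\gamma^1,\gamma^2]^2 .
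\]
Apply this to both bases, computing the brackets at $s_0$. By \eqref{flat} and \eqref{growth} we get
\begin{gather*}
|\eta'_h(0)|\le n^{-5/2}|\eta_h(0)|,\qquad |\eta'|_{t_1}\le n^{-5/2}|\eta|_{t_1},\\
|\eta_h(0)|\ge e^{cn^{17}},\qquad Ke^{-Cn^3}\le|\eta|_{t_1}\le Ke^{Cn^3}.
\end{gather*}
Integration over $s_0\le s\le s_0+1$ gives $W\ge c/\nu$.

Let $\zeta=\eta'+\lambda\eta$, with $\lambda$ chosen so that $\zeta_h(0)\perp\eta_h(0)$. Then $|\lambda|\le n^{-5/2}$ and $|[\eta,\zeta]|=\nu|\omega|$. Therefore
\[
\frac{|\langle\eta,\zeta\rangle_{t_1}|}{|\eta|_{t_1}^2\,|[\eta,\zeta]|\,W}\le\frac{Cn^{-5/2}}{|\omega|}\le\frac1{2n}.
\]
The left side does not change when $\eta$ is multiplied by a constant. Dividing $\eta$ by $|\eta|_{t_1}$, we obtain \eqref{k1} and \eqref{k2}.
\end{proof}

\subsection{Construction of a faster shear}

\begin{prop}\label{step}
Let $\varphi$ be a smooth solution on $[0,t_*]$ with $|\rho-1|\le1/2$, whose Hessian path at $a_0$ is an $n$-shear. Put $n'=\lceil e^{n^{3/2}}\rceil$. Then there is a smooth solution $\varphi'$ on an interval $[0,t_1]\subset[0,t_*]$, whose Hessian path at some $a_0'\in B_{1/n}(a_0)$ is an $n'$-shear. The new window lies in the last three quarters of the old one. Moreover:

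{\rm(a)} $\rho'(0)=\rho(0)$ outside $B_{1/n}(a_0)$, $\|\rho'(0)-\rho(0)\|_B\le C/n$, and $|\rho'-\rho|\le C/n$ on $[0,t_1]$;

{\rm(b)} if $t\le t_1$ and $\int_0^t\|D^2\varphi\|_\infty\le n$, then
\[
\|D^2\varphi'(t)-D^2\varphi(t)\|_\infty\le\frac Cn\|D^2\varphi(t)\|_\infty .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the phases.} Add the plane waves of Lemma \ref{kick}, and rescale $\zeta$ so that $[\eta,\zeta]=e^{n^{10}}/W$. By \eqref{transv}, at time $t_1$ the distance from $\zeta$ to $\bR\eta$ is at most $e^{Cn}[\eta,\zeta]\le K^{-1/2}$. So there is $\sigma=e^{O(n)}$ such that the distance from $\zeta+\sigma e_3$ to $\bR\eta$, in the norm $|\cdot|_{t_1}$, equals $1$. Put
\[
\mu=\frac{\langle\zeta+\sigma e_3,\eta\rangle_{t_1}}{[\eta,\zeta]\,W}.
\]
By \eqref{k2}, $|\mu|\le1/n$. Add one more plane wave, with amplitude $\mu$ and wave vector $\eta$, and call the resulting path $\tilde A$. The vectors
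\[
\eta^1=\sqrt{1+\mu}\;\eta,\qquad \eta^2=\zeta+\sigma e_3-\mu[\eta,\zeta]\Big(\int_0^t|\eta|_{t'}^{-2}dt'\Big)\eta
\]
are wave vectors of $\tilde A$. In this formula the norm is the one before the last wave. That wave divides $|\eta|_t^2$ by $1+\mu$, and it changes neither the orthogonal complement of $\eta$ nor the norm on it. Hence the matrix $G$ of $\eta^1,\eta^2$ for $\tilde A$ satisfies
\[
G(t_1)=I,\qquad \int_0^{t_1}\frac{dt}{G_{11}}=W,\qquad w=\sqrt{1+\mu}\;e^{n^{10}}/W\le K^{-1/2}.
\]
In particular, the first condition in \eqref{frozen} holds.

To check the second one, note that $1/G^{22}$ is the squared distance from $\eta^2$ to $\bR\eta^1$. Since $\eta^2-\sigma e_3\in\Pi(t)$, \eqref{transv} gives $G^{22}\le e^{Cn}$. Write $\eta^2_h=\lambda\eta^1_h+\xi$ with $\xi\perp\eta^1_h$. Then $|\xi|=w/|\eta^1_h|$, and $\lambda(0)=0$ by \eqref{k2}. The horizontal parts solve a closed linear system with coefficients bounded by $e^{Cn}$. So $|\dot\lambda|\le e^{Cn}w/|\eta^1_h|^2$, and thus $|\lambda|\le e^{Cn}/b$. Since $G^{11}=G^{22}G_{22}/G_{11}$, we obtain
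\[
\kappa\le e^{Cn}\big(G_{11}^{-1/2}+b^{-1}+w/G_{11}\big).
\]
By the Cauchy-Schwarz inequality,
\[
w\int_0^{t_1}\kappa\,dt\le e^{Cn}b^{-2}W^{-1/2}\le K^{-1/3}.
\]

\emph{Step 2: insertion of the pattern.} Let $r$ be as in Proposition \ref{write}. We have
\begin{equation}\label{init}
|\eta^1(0)|\ge K,\qquad |\eta^2(0)|\le e^{Cn}.
\end{equation}
Let $r_0$ be $n^{-1}\cos\theta_1$ times the Fourier partial sum of $g(\theta_2)$ of order $K^{1/2}$. By \eqref{init}, its frequencies $p$ satisfy
\[
\tfrac23|\eta^1(0)|\le|p_1\eta^1(0)+p_2\eta^2(0)|\le\tfrac43|\eta^1(0)| .
\]
By \eqref{gh}, the Fourier coefficients of $r-r_0$ have absolute sum at most $e^{Cn^9}(b+K^{-1/2})$. Hence $\|r\|_*\le2/n$. Apply Proposition \ref{insert} on $[0,t_1]$, with the trajectory of the cell flow for which $\theta(t_1)=0$. Together with Remark \ref{plane}, this gives $\varphi'$ and property (a).

Suppose that $\int_0^t\|D^2\varphi\|_\infty\le n$. Then on $[0,t]$ the length of any wave vector of $\tilde A$ changes by a factor at most $e^{Cn}$. By \eqref{init}, $G_{11}\ge K^2e^{-Cn}$ and $G_{22}\le e^{Cn}$ there. So Proposition \ref{write}(iii) applies at time $t$. Since
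\[
\Big|\sum\partial_{il}\phi\;\eta^i\otimes\eta^l\Big|\le|\tilde A|\,|\M-I|,
\]
property (b) follows from Proposition \ref{insert}(c) and Remark \ref{plane}.

\emph{Step 3: the new window.} The new path is $A'=\tilde A+\sum\Phi_{il}\,\eta^i\otimes\eta^l$, where $\Phi(t)=D^2\phi(t,\theta(t))$. Let $\eta^3$ be the wave vector of $\tilde A$ which completes $\eta^1,\eta^2$ to an orthonormal basis at $t_1$. Put $o=([\eta^1,\eta^3],[\eta^2,\eta^3])$, so that $|o|\le e^{Cn}$. At time $t_1$ the vector $J\eta^1$ has length $e^{O(n)}$ by \eqref{transv}. Its products with $\eta^1$ and $\eta^2$ are $0$ and $-w$. Hence $|o_1|=e^{O(n)}$.

By \eqref{wave}, $\xi=p_1\eta^1+p_2\eta^2+z\eta^3$ is a wave vector of $A'$ exactly when $z$ is constant and
\begin{equation}\label{p}
\dot p=-\Phi\big(z\,o+w(p_2,-p_1)\big).
\end{equation}
Let $\pi_1\eta^1+\pi_2\eta^2$ be the projection of $\eta^3$ on the span of $\eta^1,\eta^2$, orthogonal for $\tilde A^{-1}$. Let $\ell(t)$ be the distance from $\eta^3$ to this span. With $M=G^{-1}+\Phi$, direct inversion of $A'$ gives
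\begin{equation}\label{newnorm}
\xi\cdot(A')^{-1}\xi=(p+z\pi)\cdot M^{-1}(p+z\pi)+\ell^2z^2 .
\end{equation}

Consider the interval $I=[t_1-\Lambda^{-1/3},t_1]$. On it, $G$, $\pi$ and $\ell$ have $C^2$ norms at most $e^{Cn}$. So $|G-I|$, $|\ell-1|$ and $|\dot\pi-\dot\pi(t_1)|$ are at most $\Lambda^{-1/4}$. Also $1-\beta\le1/K$ and $|\theta(t)|\le Cw$ on $I$. By Propositions \ref{write}(ii) and \ref{amp},
\[
M=\sD(I+O(\Lambda^{-1/4}))\sD\qquad\text{on }I .
\]
Put $q=\sD^{-1}(p+z\pi)$. Then \eqref{newnorm} equals $(1+O(\Lambda^{-1/4}))(|q|^2+z^2)$. Equation \eqref{p} becomes
\begin{equation}\label{q}
\dot q=z\big(v+O(e^{Cn}\Lambda^{1/4})\big)+O\big(K^{-1/3}|q|\big),\qquad v=\sD^{-1}(\dot\pi(t_1)+o)-\sD o .
\end{equation}
The first component of $v$ is $-\Lambda^{1/2}o_1+O(1)$. So $\nu':=|v|=\Lambda^{1/2}e^{O(n)}$.

Let the new window be $[t_0',t_1]$, of length $(n')^{40}/\nu'$. Since $\log n'\le2n^{3/2}$ and $\log\Lambda\ge n^2/2$, it is contained in $I$. Since $\Lambda^{-1/3}<1/\nu$, it lies in the last three quarters of the old window. Let $\hat\zeta^1,\hat\zeta^2$ be the wave vectors of $A'$ with $(q,z)=(v/\nu',0)$ and $(q,z)=(0,1)$ at $t_0'$. By \eqref{q}, with $s'=\nu'(t-t_0')$, the vector $x\hat\zeta^1+z\hat\zeta^2$ has
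\[
q=(x+s'z)\,v/\nu'+O(\Lambda^{-1/5})\,|(x+s'z,z)|
\]
in the new window. This gives (S1), with constants close to $1$. Furthermore,
\[
[\hat\zeta^1,\hat\zeta^2]=\frac{o\cdot\sD v}{\nu'}+O(K^{-1/3})=\frac{-\Lambda o_1^2+O(e^{Cn})}{\nu'} .
\]
So $|[\hat\zeta^1,\hat\zeta^2]|/\nu'=e^{O(n)}$, and (S2) holds for $n'$ with room to spare.

\emph{Step 4: bounds on $[0,t_1]$.} Call a quantity \emph{admissible} if it is at most $\exp(e^{Cn})$. Since $t_1$ and $\|\tilde A\|_{C^2}$ are at most $e^{Cn}$, the solution matrix of \eqref{wave} for $\tilde A$ and its inverse are admissible. Hence so are $|G^{-1}|$ and the $C^2$ norms of $G$ and $\eta^i$. By Proposition \ref{write}(i) and Lemma \ref{unif}, $\|\varrho\|_{H^{10}}$ and $\|\phi\|_{H^{12}}$ are admissible.

Differentiate \eqref{cell} twice in time. The functions $\partial_t\phi$ and $\partial_t^2\phi$ solve linear elliptic equations with admissible ellipticity constants, coefficients and right-hand sides. Sobolev estimates for these equations are polynomial in those quantities. So $\|\Phi\|_{C^2}$ and $\|A'\|_{C^2}$ are admissible. The same is true of $|(A')^{-1}|$, because $\det A'\ge1/4$.

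The homogeneous part of \eqref{p} is the equation for gradients transported by the cell flow. By Proposition \ref{write}(i), its solution matrix is bounded by $e^{Cn^9}$. By Duhamel's formula, $|\hat\zeta^1|$ and $|\hat\zeta^2|$ are admissible on $[0,t_1]$. Since $\exp(e^{Cn})\le e^{n'}/2$, (S3) holds for $n'$.
\end{proof}

\section{Passage to the limit}\label{sec-lim}

We now prove Theorem \ref{main}. Let $n_1$ be large. The density $\rho_1=1+n_1^{-1}\cos2\pi y_1$ is a steady solution, and its Hessian path at the origin is $\diag(1+1/n_1,1,1)$. This path has the wave vectors $\zeta^1=e_1$ and $\zeta^2=e_2+(t/n_1)e_1$. So it is an $n_1$-shear, with $\nu=1/n_1$ and window $[0,n_1^{41}]$.

Applying Proposition \ref{step} repeatedly, we obtain smooth solutions $\varphi_j$, integers $n_{j+1}=\lceil\exp(n_j^{3/2})\rceil$, and nested windows. We have $\sum_j1/n_j\le2/n_1$, so the condition $|\rho_j-1|\le1/2$ is preserved. Let $T_*\le n_1^{41}$ be a point common to all the windows. Every $\varphi_j$ is defined on $[0,T_*]$.

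By Proposition \ref{step}(a), $\rho_j(0)$ converges in $B$ to a density $\rho_0$ with $\|\rho_0-1\|_B\le C/n_1$. The balls in which the data are modified shrink to one point, so $\rho_0$ is smooth elsewhere. The densities $\rho_j$ converge uniformly on $[0,T_*]\times\bT^3$ to a continuous function $\rho$.

Put $\mathcal I_j(t)=\int_0^t\|D^2\varphi_j\|_\infty$. In the window of an $n$-shear, (S1) and (S2) give
\[
\frac\nu n\le|[\zeta^1,\zeta^2-s\zeta^1]|\le|A|\,|\zeta^1|_t\,|\zeta^2-s\zeta^1|_t\le4|A| .
\]
The first quarter of the $j$-th window precedes $T_*$. Therefore $\mathcal I_j(T_*)\ge n_j^{39}/16>n_j$. Define $\tau_j<T_*$ by $\mathcal I_j(\tau_j)=n_j$.

By Proposition \ref{step}(b), $\mathcal I_{j+1}(\tau_j)\le2n_j<n_{j+1}$. So the sequence $\tau_j$ increases to a limit $T\le T_*$. For all $i\ge j$ and $t\le\tau_j$ the same property gives
\[
\|D^2\varphi_{i+1}(t)-D^2\varphi_i(t)\|_\infty\le\frac C{n_i}\|D^2\varphi_i(t)\|_\infty .
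\]
Hence $\varphi_i$ converges in $C([0,\tau_j];C^2)$. The limit $\varphi$ satisfies $\|D^2\varphi(t)\|_\infty\ge\frac12\|D^2\varphi_j(t)\|_\infty$ on $[0,\tau_j]$. Thus $(\rho,\varphi)$ is a classical solution on $[0,T)$, and
\[
\int_0^T\|D^2\varphi\|_\infty\,dt\ge\frac{n_j}2\qquad\text{for every }j .
\]
This is \eqref{blow}. Taking $n_1=\lceil C/\eps\rceil$ completes the proof. \qed

\section{Uniqueness and short time existence}\label{sec-uniq}

The following stability estimate is of the kind used for weak-strong uniqueness in \cite{FT}.

\begin{lem}\label{stab}
Let $\tilde\varphi\in C([0,t_*];C^2)$, with $\tilde\varphi-|y|^2/2$ periodic and $M^{-1}I\le D^2\tilde\varphi\le MI$. Suppose that $\tilde\rho=\det D^2\tilde\varphi$ solves the continuity equation with velocity $J(y-\nabla\tilde\varphi)+v$, where $v$ is smooth and periodic. Then every weak solution of \eqref{SG} with initial density $\tilde\rho(0)$ satisfies
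\[
\|\nabla\varphi(t)-\nabla\tilde\varphi(t)\|_{L^2(\rho(t))}\le C(M,t_*)\|v\|_\infty .
\]
If $v=0$, then $\rho=\tilde\rho$.
\end{lem}

\begin{proof}
By the superposition principle \cite[Theorem 8.2.1]{AGS}, there is a random curve $Y_t$ in $\bR^3$ with $\dot Y=U(t,Y)$, whose law modulo $\bZ^3$ is $\rho(t)$. Let $\tilde Y_t$ be the trajectory of $J(y-\nabla\tilde\varphi)+v$ with $\tilde Y_0=Y_0$. Its law modulo $\bZ^3$ is $\tilde\rho(t)$. Both $X=\nabla\varphi(Y)$ and $\tilde X=\nabla\tilde\varphi(\tilde Y)$ are uniformly distributed modulo $\bZ^3$. The Legendre transforms satisfy
\begin{align*}
\tilde P(X)-\tilde P(\tilde X)&\ge\tilde Y\cdot(X-\tilde X)+|X-\tilde X|^2/(2M),\\
P(\tilde X)-P(X)&\ge Y\cdot(\tilde X-X).
\end{align*}
Add these inequalities and take expectations. The left side gives zero, because $\tilde P-P$ is periodic. Hence $\|X-\tilde X\|_2\le2M\|Y-\tilde Y\|_2$. Since
\[
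\frac d{dt}(Y-\tilde Y)=J(Y-\tilde Y)-J(X-\tilde X)-v,
\]
Gronwall's inequality bounds $\|Y-\tilde Y\|_2$ by $C\|v\|_\infty$. Finally, $|\nabla\varphi(Y)-\nabla\tilde\varphi(Y)|\le|X-\tilde X|+M|Y-\tilde Y|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Uniqueness is the case $v=0$ of Lemma \ref{stab}. For existence, write $\varphi=|y|^2/2+u$. The Monge-Amp\`ere equation becomes
\[
\Delta u=\rho-1-\sigma_2(D^2u)-\sigma_3(D^2u),
\]
where $\sigma_k$ are the elementary symmetric functions of the eigenvalues.

The multilinear forms associated with $\sigma_2$ and $\sigma_3$ are bounded for the norm $\|D^2u\|_B$. Indeed, evaluate one of them on dyadic blocks $u_i$, and let $u_1$ have the highest frequency $2^{j_1}$. The result has frequencies at most $C2^{j_1}$. It can be written as $\partial_{ab}(C^{ab}u_1)$, where $C^{ab}$ is multilinear in the Hessians of the other blocks. So its $j$-th dyadic block is bounded by $C4^{j-j_1}\prod\|D^2u_i\|_\infty$, and these bounds can be summed.

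The operator $D^2\Delta^{-1}$ is bounded on the functions in $B$ with mean zero. By the contraction principle, for small $\|\rho-1\|_B$ the map $\rho\mapsto D^2u$ is Lipschitz in $B$, and $\|D^2u\|_B\le C\|\rho-1\|_B$.

For a divergence free Lipschitz velocity, Vishik's transport estimate (\cite{Vi}; see also \cite[Section 3.2]{BCD}) states that
\[
\|\rho(t)-1\|_B\le C\|\rho_0-1\|_B\Big(1+\int_0^t\|\nabla U\|_\infty\Big).
\]
Thus the smooth solutions with mollified data satisfy $\|\rho(t)-1\|_B\le C\eps e^{C\eps t}$ as long as the right side is small. So they exist for $t\le c\,\eps^{-1}\log(1/\eps)$, with uniformly bounded Hessians. A subsequence converges to a weak solution with Lipschitz velocity. The transport estimate and the density of smooth functions in $B$ show that $\rho$ is continuous in time with values in $B$. Then so is $D^2\varphi$, and the solution is classical.
\end{proof}

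\end{document}
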